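\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]
 {\noindent\emph{\textbf{#1}}\\ $\lhd$~}{~$\rhd$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Var}{\mathbf{Var}_\mu}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}

\title{\sl Dimension-free concentration at every rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize dimension-free concentration of measure for all rates between
exponential and Gaussian. Let $\mu$ be a probability measure on a Polish metric
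space, with Poincar\'e constant $C_P$. Let $e^{-\Psi(t)}$ be the supremum of
$\mu(B)/(1-\mu(A))$ over the sets such that $\mu(A)\geq1/2$ and $d(A,B)\geq t$.
We prove that the two-level function
$$
c_\mu(t)=\left\{\begin{array}{ll}
t^2/C_P&\text{if }t\leq\sqrt{C_P},\\
1+\Psi(t)&\text{if }t>\sqrt{C_P},
\end{array}\right.
$$
determines the concentration function of the powers of $\mu$, up to universal
constants. In particular, dimension-free concentration of order $e^{-t^r}$,
$1<r<2$, always implies Talagrand's two-level inequality. We also obtain
necessary and sufficient conditions for the transportation inequalities $T_p$,
$1<p\leq2$, on any Polish space, and a two-sided estimate for arbitrary finite
products.
\end{abstract}

\section{Introduction}

A probability measure $\mu$ on a metric space $(E,d)$ satisfies dimension-free
concentration with rate $\Phi$ if there exist $a,b>0$ such that, for all $t>0$,
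\begin{equation}\label{eq-conc}
\alpha_\mu(t)\leq b\,e^{-a\Phi(t)},
\end{equation}
where
$$
\alpha_\mu(t):=\sup_{n\geq1}\ \sup\left\{\mu^{\otimes n}(B)\,;\
\mu^{\otimes n}(A)\geq\tfrac12,\ d_2(A,B)\geq t\right\}.
$$
Here $d_2(x,y)^2=\sum_i d(x_i,y_i)^2$, and the distance between two sets is the
infimum of the distances between their points. In the whole paper, metric spaces
are complete and separable, sets and functions are Borel, and $\mu$ is not a
Dirac mass. A \emph{cost} is a continuous nondecreasing function
$c:[0,\infty)\to[0,\infty)$ with $c(0)=0$. We write
$$
\T_c(\nu,\nu'):=\inf_\pi\int c(d(x,y))\,d\pi(x,y),
$$
where $\pi$ runs over the couplings of $\nu$ and $\nu'$. When $c(t)=t^p$ this is
$W_p^p$. The relative entropy is denoted by $H(\nu|\mu)$.

\medskip

The two extreme rates are understood. The inequality $T_2$, that is
$W_2^2(\nu,\mu)\leq\kappa H(\nu|\mu)$, gives \eqref{eq-conc} with $\Phi(t)=t^2$
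\cite{marton,tal96}, and Gozlan \cite{goz09} proved the converse. At the other
end, Gozlan, Roberto and Samson \cite{grs15} proved that \eqref{eq-conc} with
$\Phi(t)=t$ is equivalent to the Poincar\'e inequality: for all bounded Lipschitz
functions $f$,
\begin{equation}\label{eq-poinc}
\Var(f)\leq C_P\int|\nabla^-f|^2d\mu,\qquad\text{where }\
|\nabla^-f|(x):=\limsup_{y\to x}\frac{(f(x)-f(y))_+}{d(x,y)}.
\end{equation}
The slope is $0$ at isolated points. For an absolutely continuous measure on
$\R^m$, \eqref{eq-poinc} is the usual inequality. From now on
$C_P\in(0,\infty]$ is the best constant and $\sigma:=\sqrt{C_P}$.

\medskip

This paper deals with the rates in between, such as $t^r$ with $1<r<2$. Several
sufficient conditions are known: the inequalities of Lata{\l}a and Oleszkiewicz
\cite{lo}, the modified logarithmic Sobolev inequalities of Gentil, Guillin and
Miclo \cite{ggm1,ggm2}, and the Orlicz inequalities of \cite{bcr}. The measure
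with density proportional to $e^{-|x|^r}$ has a stronger property, found by
Talagrand \cite{tal95}: if $\mu^{\otimes n}(A)\geq1/2$ then
\begin{equation}\label{eq-two}
\mu^{\otimes n}\left(A+\sqrt u\,B_2+u^{1/r}B_r\right)\geq1-2e^{-u/\kappa},
\qquad u>0,
\end{equation}
where $B_r=\{x;\ \sum_i|x_i|^r\leq1\}$. Gozlan \cite{goz09} showed that this
two-level property amounts to a transportation inequality. Barthe and Strzelecki
\cite{bs} deduced it from the Lata{\l}a--Oleszkiewicz inequality, in analogy with
the theorem of Bobkov and Ledoux \cite{bl} for $r=1$.

To our knowledge two questions remained open for every $r\in(1,2)$. Which
measures satisfy \eqref{eq-conc} with rate $t^r$? Does \eqref{eq-conc} alone
imply \eqref{eq-two}, as it does for $r=1$? We answer both, by computing
$\alpha_\mu$ for every measure. Besides $C_P$, the answer involves one function,
defined on $E$ itself.

\begin{definition}
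For $t>0$, let
$$
\Psi(t):=\inf\left\{\log\frac{1-\mu(A)}{\mu(B)}\,;\
\mu(A)\geq\tfrac12,\ \mu(B)>0,\ d(A,B)\geq t\right\}\in[0,\infty].
$$
The two-level function of $\mu$ is
\begin{equation}\label{def-c}
c_\mu(t):=\left\{\begin{array}{ll}
t^2/\sigma^2&\text{if }0\leq t\leq\sigma,\\
1+\Psi(t)&\text{if }t>\sigma,
\end{array}\right.
\end{equation}
with $c_\mu=0$ if $\sigma=\infty$. Both $\Psi$ and $c_\mu$ are nondecreasing.
\end{definition}

\begin{remark}
Equivalently, $e^{-\Psi(t)}$ is the supremum of the conditional probabilities
$\mu(F\geq t\,|\,F>0)$ over the $1$-Lipschitz functions $F$ with
$0<\mu(F>0)\leq1/2$. The conditioning matters. Take on $\R$ a density
proportional to $e^{-|x|}$ for $|x|<1$, and to $e^{-|x|-4^k}$ for
$2^{k-1}\leq|x|<2^k$, $k\geq1$. This measure has subgaussian tails. It satisfies
\eqref{eq-poinc}, being a Lipschitz image of the symmetric exponential law. But
the half-lines $A=(-\infty,2^k]$, $B=[2^k+t,\infty)$ with $k\to\infty$ give
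$\Psi(t)\leq t$.
\end{remark}

Our main result is the following.

\begin{theorem}\label{th-main}
There is a universal constant $a>0$ such that, for every $\mu$ and every $t>0$,
$$
\frac13\,e^{-7\,\Theta(t)}\leq\alpha_\mu(t)\leq2\,e^{-a\,\Theta(t)},
\qquad\text{where }\ \Theta(t):=\inf_{0<s\leq t}\frac{t^2}{s^2}\,c_\mu(s).
$$
\end{theorem}

It rests on a transportation inequality adapted to the measure. We say that a
pair $(f,g)$ of bounded functions is \emph{$c$-admissible} if
$g(x)-f(y)\leq c(d(x,y))$ for all $x,y$, and we set
$$
\Delta(\mu,c):=\sup\left\{\log\int e^gd\mu+\log\int e^{-f}d\mu\,;\
(f,g)\text{ is $c$-admissible}\right\}\geq0.
$$
The equality $\Delta(\mu,c)=0$ is Maurey's property $(\tau)$ \cite{maurey}.

\begin{theorem}\label{th-transport}
There is a universal constant $\la>0$ such that the following holds for every
$\mu$ and every cost $c$.
\begin{enumerate}
\item If $c(2t)\leq\la\,c_\mu(t)$ for all $t$, then $\Delta(\mu,c)=0$, and
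$\T_c(\nu,\nu')\leq H(\nu|\mu)+H(\nu'|\mu)$ for all $\nu,\nu'$.
\item If $\T_c(\nu,\mu)\leq H(\nu|\mu)$ for all $\nu$, then
$c(t)\leq2(1+\Psi(t))$ for all $t>0$, and
$\liminf_{t\to0}c(t)/t^2\leq1/(2C_P)$.
\end{enumerate}
\end{theorem}

We now consider an unbounded cost $\Phi$ such that
\begin{equation}\tag{\bf H}
\Phi(t)=t^2\ \text{ for }t\leq1,\qquad\Phi(t)/t^2\ \text{ is nonincreasing}.
\end{equation}
The basic examples are $\Phi(t)=\min(t^2,t^r)$, $1\leq r\leq2$.

\begin{corollary}\label{cor-main}
Under $(\bf H)$, the following statements are equivalent.
\begin{enumerate}
\item[(i)] $\mu$ satisfies dimension-free concentration with rate $\Phi$.
\item[(ii)] $K:=C_P+\sup_{t>0}\dfrac{\Phi(t)}{1+\Psi(t)}$ is finite.
\item[(iii)] For some $\kappa$ and all $\nu$,
$\T_\Phi(\nu,\mu)\leq\kappa H(\nu|\mu)$.
\item[(iv)] For some $\kappa'$ and all $n,u$, we have
$\mu^{\otimes n}(A)\mu^{\otimes n}(B)\leq e^{-u/\kappa'}$ whenever
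$\sum_i\Phi(d(x_i,y_i))\geq u$ on $A\times B$.
\end{enumerate}
The best constant in (iii) satisfies $K/3\leq\kappa\leq4K/\la$, and one can take
$\kappa'=4K/\la$.
\end{corollary}

For $\Phi(t)=\min(t^2,t^r)$ on $\R^m$, statement (iv) gives \eqref{eq-two}. For
$\Phi(t)=t^2$ we obtain a criterion for $T_2$ on any Polish space: its best
constant is, up to universal factors,
$$
C_P+\sup_{\mu(A)\geq1/2,\ \mu(B)>0,\ A\cap B=\emptyset}\
\frac{d(A,B)^2}{1+\log\big((1-\mu(A))/\mu(B)\big)}.
$$
No attempt is made to optimize the universal constants.

\bigskip

Theorem~\ref{th-transport} is proved in Section~\ref{sec-proof}. The plan is
taken from Gentil, Guillin and Miclo \cite{ggm2}. To obtain an inequality with a
two-level function, they cut the test function at a fixed height. The part below
the cut is controlled by a variance, hence by the Poincar\'e inequality, and the
part above it by a Hardy inequality fitted to the tail of the measure. We make
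the same cut in a pair of Kantorovich potentials. Large values are treated in
Subsection~\ref{sec-large}, where $\Psi$ replaces the Hardy condition, and small
values in Subsection~\ref{sec-small}.

Let us recall the two classical tools that we use. Kantorovich duality
\cite[Theorem~5.10]{villani} says that $\T_c(\nu,\nu')$ is the supremum of
$\int g\,d\nu-\int f\,d\nu'$ over $c$-admissible pairs. The entropy inequality
says that, for bounded $g$,
\begin{equation}\label{eq-ent}
\int g\,d\nu\leq H(\nu|\mu)+\log\int e^gd\mu,
\end{equation}
with equality when $\nu$ is proportional to $e^g\mu$. Together they give, as in
\cite{bg},
\begin{equation}\label{eq-dual}
\T_c(\nu,\nu')\leq H(\nu|\mu)+H(\nu'|\mu)+\Delta(\mu,c).
\end{equation}

In Section~\ref{sec-app} we prove Theorem~\ref{th-main} and
Corollary~\ref{cor-main}, and we give two complements.
\begin{itemize}
\item In any finite product, with factors that need not be equal, concentration
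is determined up to constants by a sum of one-factor quantities, and by the
sublevel sets of sums $\sum_if_i(x_i)$ (Theorem~\ref{th-finite}).
\item For $1<p<2$, the inequality $T_p$ holds if and only if $\mu$ has
subgaussian tails and satisfies an $L^q$ Poincar\'e inequality, with
$1/p+1/q=1$ (Theorem~\ref{th-p}).
\end{itemize}

We end with the works closest to Theorem~\ref{th-transport}. On the real line,
Gozlan \cite{goz12} characterized transportation inequalities for convex costs,
quadratic near $0$, by the Poincar\'e inequality and a condition on the monotone
map from the exponential law. Our theorem is a version of this criterion for
arbitrary spaces. Lata{\l}a and Wojtaszczyk \cite{lw} deduced relative bounds
such as $\Psi$ from property $(\tau)$. Their converse starts from a set
inequality at all scales, which contains Cheeger's inequality. Such ratios also
govern products with the supremum distance \cite{bh}. In general spaces,
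\cite{grs11,grs13} characterize transportation inequalities by restricted
logarithmic Sobolev inequalities. Truncation and the Poincar\'e inequality were
used in \cite{cg} to obtain sufficient conditions for $T_2$.

\section{Proof of the transportation inequality (Theorem~\ref{th-transport})}
\label{sec-proof}

We first insert a third function between two potentials. Its median fixes the
height of the cut. We call $(f,h,g)$ a \emph{$c$-triple} if $(f,h)$ and $(h,g)$
are $c$-admissible and $0$ is a median of $h$. Then $g\leq h\leq f$, and we put
$$
z:=g_++f_-,\qquad\rho:=\min(f-g,1).
$$
At most one of $g_+$ and $f_-$ is nonzero at a given point, and
$0\leq z\leq|h|$.

\begin{lemma}\label{lem-triple}
Let $c$ be a cost.
\begin{enumerate}
\item If $(f,g)$ is admissible for $t\mapsto c(t/2)$, there exist $m\in\R$ and
$h$ such that $(f-m,h,g-m)$ is a $c$-triple.
\item For every $c$-triple and every $0<\la\leq1/4$,
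\begin{equation}\label{eq-key}
\log\int e^{\la g}d\mu+\log\int e^{-\la f}d\mu
\leq2\la^2\int z^2e^{z/4}d\mu-\frac\la4\int\rho\,d\mu.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The function $h_0(x)=\inf_y\{f(y)+c(d(x,y))\}$ is bounded and upper
semicontinuous, and $(f,h_0)$ is $c$-admissible. For all $x,w,y$ we have
$c(d(x,y)/2)\leq c(d(x,w))+c(d(w,y))$, because $c$ is nondecreasing. Hence
$(h_0,g)$ is $c$-admissible. Let $m$ be a median of $h_0$ and $h=h_0-m$.

For the second point, we claim that pointwise
$$
e^{\la g}+e^{-\la f}\leq e^{\la z}+e^{-\la(z+\rho)}.
$$
If $g>0$ then $g=z$ and $f\geq z+\rho$. The case $f<0$ is symmetric. If
$g\leq0\leq f$ then $z=0$, and the claim follows from
$(1-e^{\la g})(1-e^{-\la f})\geq0$.

Let $w=1-e^{-\la\rho}$, so that $\la\rho/2\leq w\leq\la\rho$. The right-hand
side of the claim is
$$
2\cosh(\la z)-e^{-\la z}w\leq2+\la^2z^2e^{\la z}-\frac{\la\rho}2+\la^2z\rho.
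$$
Since $z\rho\leq(z^2+\rho)/2$, this is at most
$2+2\la^2z^2e^{z/4}-\la\rho/4$. We integrate and use $\log x\leq x-1$.
\end{proof}

It remains to compare the two integrals on the right of \eqref{eq-key}. We
compare each of them with $\int\min(h^2,1)\,d\mu$.

\subsection{Large values}\label{sec-large}

\begin{lemma}\label{lem-tail}
There is a universal constant $C_0$ such that, if a $c$-triple satisfies
$\mu(z>s)\leq Me^{-s/2}$ for all $s\geq1$, then
$$
\int z^2e^{z/4}d\mu\leq2\int\min(h^2,1)\,d\mu+C_0M.
$$
\end{lemma}

\begin{proof}
Let $\phi(s)=s^2e^{s/4}$. On $\{z\leq1\}$ we have $\phi(z)\leq2\min(h^2,1)$,
because $z\leq|h|$. The integral over $\{z>1\}$ equals
$\phi(1)\mu(z>1)+\int_1^\infty\phi'(s)\mu(z>s)\,ds$, which is at most $C_0M$.
\end{proof}

\begin{proposition}\label{prop-large}
Assume that $c(t)\leq1+\Psi(t)$ for all $t>0$. Then every $c$-triple satisfies
$$
\int z^2e^{z/4}d\mu\leq C_1\int\min(h^2,1)\,d\mu,\qquad C_1:=2+4eC_0.
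$$
\end{proposition}

\begin{proof}
Let $s\geq1$, $A=\{h\leq s/2\}$ and $B=\{g>s\}$, so that $\mu(A)\geq1/2$.
Suppose that $\mu(B)>0$ and put $t=d(A,B)$. We have $c(d(x,y))\geq s/2$ on
$A\times B$, so $c(t)\geq s/2$ by continuity. Therefore $t>0$ and
$\Psi(t)\geq s/2-1$. By the definition of $\Psi$,
$$
\mu(g>s)\leq e^{1-s/2}\mu(h>s/2),
$$
and this is also true when $\mu(B)=0$. The sets $A=\{h\geq-s/2\}$ and
$B=\{f<-s\}$ give in the same way $\mu(f<-s)\leq e^{1-s/2}\mu(h<-s/2)$. Adding
the two bounds,
$$
\mu(z>s)\leq e^{1-s/2}\mu(|h|>1/2)\leq4e^{1-s/2}\int\min(h^2,1)\,d\mu.
$$
Lemma~\ref{lem-tail} concludes.
\end{proof}

\subsection{Small values}\label{sec-small}

In this subsection $1<p\leq2$ and $1/p+1/q=1$. Only $p=2$ is needed for
Theorem~\ref{th-transport}. We denote by $V_q$ the best constant in
$$
\Var(f)\leq V_q\left(\int|\nabla^-f|^qd\mu\right)^{2/q},
\qquad f\text{ bounded and Lipschitz},
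$$
so that $V_2=C_P$. The next lemma is a form, without time derivative, of the
Hamilton--Jacobi estimate for infimum convolutions \cite{bgl,ags}.

\begin{lemma}\label{lem-slope}
Let $s>0$ and let $\varphi,\psi:E\to[-1/2,1/2]$ satisfy
$\psi(x)-\varphi(y)\leq s\,d(x,y)^p$ for all $x,y$. There exists a Lipschitz
function $k$ such that
$$
\psi\leq k\leq\varphi,\qquad|\nabla^-k|\leq4s^{1/p}(k-\psi)^{1/q}.
$$
\end{lemma}

\begin{proof}
Let $k(x)=\inf_y\{\varphi(y)+2s\,d(x,y)^p\}$. Clearly $\psi\leq k\leq\varphi$.
The infimum does not change if $2s\,d^p$ is replaced by $\min(2s\,d^p,1)$, so $k$
is Lipschitz.

Fix $x$, let $x'\neq x$ and $\delta=d(x,x')$. Choose $y$ such that
$\varphi(y)+2s\,d(x',y)^p\leq k(x')+\delta^2$, and put $D=d(x,y)$. Note that $D$
stays bounded as $\delta\to0$. By convexity,
$d(x',y)^p\geq D^p-2D^{p-1}\delta$, whence
$$
\varphi(y)+2sD^p\leq k(x')+4sD^{p-1}\delta+\delta^2.
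$$
The left-hand side is at least $\psi(x)+sD^p$, so
$\limsup_{x'\to x}sD^p\leq k(x)-\psi(x)$. It is also at least $k(x)$, so
$|\nabla^-k|(x)\leq4s\limsup_{x'\to x}D^{p-1}$. These two bounds give the lemma.
\end{proof}

\begin{proposition}\label{prop-small}
Assume that $V_q<\infty$ and that $\min(c(t),1)\leq st^p$ for all $t$. Then every
$c$-triple satisfies
$$
\int\min(h^2,1)\,d\mu\leq256\,V_q\,s^{2/p}\left(\int\rho\,d\mu\right)^{2/q}
+16\int\rho\,d\mu.
$$
\end{proposition}

\begin{proof}
Let $\varphi$ and $\psi$ be the truncations of $h$ and $g$ to $[-1/2,1/2]$. Then
$\psi(x)-\varphi(y)\leq\min(c(d(x,y)),1)$, so Lemma~\ref{lem-slope} applies.
Moreover $0\leq\varphi-\psi\leq\rho\leq1$. Hence
$$
\Var(\varphi)\leq2\Var(k)+2\int(\varphi-k)^2d\mu
\leq32\,V_q\,s^{2/p}\left(\int\rho\,d\mu\right)^{2/q}+2\int\rho\,d\mu.
$$
Since $0$ is a median of $\varphi$, we have
$\int\varphi^2d\mu\leq2\Var(\varphi)$. Finally $\min(h^2,1)\leq4\varphi^2$.
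\end{proof}

For the converse statements we need the usual linearization.

\begin{lemma}\label{lem-lin}
Let $f$ be bounded and $L$-Lipschitz, and let
$Q_\e f(x)=\inf_y\{f(y)+d(x,y)^p/(p\e^{p-1})\}$. Then
$0\leq f-Q_\e f\leq\e L^q/q$ and
$$
\limsup_{\e\to0}\frac1\e\int(f-Q_\e f)\,d\mu\leq\frac1q\int|\nabla^-f|^qd\mu.
$$
\end{lemma}

\begin{proof}
Young's inequality gives $\ell t-t^p/(p\e^{p-1})\leq\e\ell^q/q$ for
$\ell,t\geq0$, which proves the first bound. Only the points $y$ with
$d(x,y)\leq\e(pL)^{1/(p-1)}$ matter in the infimum. So the same inequality gives
$\limsup_{\e\to0}(f-Q_\e f)/\e\leq|\nabla^-f|^q/q$ pointwise, and we apply
Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-transport}]
Take $\la=1/(8\cdot272\,C_1)$.

1. We may assume that $\sigma<\infty$, since otherwise $c=0$. The cost
$\tilde c(t)=c(2t)/\la$ is below $c_\mu$. Therefore $\tilde c\leq1+\Psi$ and
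$\min(\tilde c(t),1)\leq t^2/C_P$. Every $c$-admissible pair can be written
$(\la f,\la g)$, with $(f,g)$ admissible for $\tilde c(\cdot/2)$. By
Lemma~\ref{lem-triple}, after subtracting a common constant, $f$ and $g$ belong
to a $\tilde c$-triple. Propositions~\ref{prop-large} and~\ref{prop-small}, with
$p=2$ and $s=1/C_P$, give
$$
\int z^2e^{z/4}d\mu\leq272\,C_1\int\rho\,d\mu.
$$
Thus the right-hand side of \eqref{eq-key} is nonpositive, and
$\Delta(\mu,c)=0$. The transportation inequality follows from \eqref{eq-dual}.

2. Taking $\nu$ proportional to $e^g\mu$, we see that every $c$-admissible pair
satisfies
\begin{equation}\label{eq-bg}
\log\int e^gd\mu\leq\int f\,d\mu.
\end{equation}
Let $A,B$ be as in the definition of $\Psi(t)$, and let $\eta=1-\mu(A)\leq1/2$.
We may assume that $\gamma=c(t)>0$. The pair $f=\gamma\mathbf1_{E\setminus A}$,
$g=\gamma\mathbf1_B$ is $c$-admissible. By \eqref{eq-bg} and convexity,
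$$
\mu(B)(e^\gamma-1)\leq e^{\gamma\eta}-1\leq2\eta\,(e^{\gamma/2}-1).
$$
Hence $\mu(B)\leq2\eta e^{-\gamma/2}$, and $c(t)\leq2\Psi(t)+2\log2$.

Now let $0<\ell<\liminf_{t\to0}c(t)/t^2$, let $f$ be bounded and Lipschitz, and
take $p=2$ in Lemma~\ref{lem-lin}. We have
$$
2\ell\e\,\big(Q_\e f(x)-f(y)\big)\leq\min\big(\ell\,d(x,y)^2,\ 2\ell\e\osc f\big),
$$
so $(2\ell\e f,2\ell\e Q_\e f)$ is $c$-admissible for small $\e$. Expanding
\eqref{eq-bg} to second order gives
$$
2\ell^2\e^2\Var(f)\leq\ell\e^2\int|\nabla^-f|^2d\mu+o(\e^2).
$$
Therefore $C_P\leq1/(2\ell)$.
\end{proof}

\section{Classical properties and applications}\label{sec-app}

\subsection{Tensorisation and dimension-free concentration}

The following property is due to Maurey \cite{maurey}.

\begin{proposition}\label{prop-tens}
Let $(E_i,d_i,\mu_i)$, $1\leq i\leq n$, be metric probability spaces, let $c_i$
be costs and let $P=\mu_1\otimes\dots\otimes\mu_n$. If
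$\sum_ic_i(d_i(x_i,y_i))\geq u\geq0$ on $A\times B$, then
$$
P(A)P(B)\leq\exp\Big(-u+\sum_i\Delta(\mu_i,c_i)\Big).
$$
\end{proposition}

\begin{proof}
We may assume that all $\Delta_i=\Delta(\mu_i,c_i)$ are finite. We show by
induction that
$$
\log\int e^GdP+\log\int e^{-F}dP\leq\sum_i\Delta_i
$$
whenever $F,G$ are bounded and $G(x)-F(y)\leq\sum_ic_i(d_i(x_i,y_i))$. Integrating
in the first $n-1$ variables, put $g(x_n)=\log\int e^{G(\cdot,x_n)}$ and
$f(y_n)=-\log\int e^{-F(\cdot,y_n)}$. By the induction hypothesis,
$(f+\sum_{i<n}\Delta_i,\,g)$ is $c_n$-admissible, which gives the inequality for
$n$. We then choose $G=u\mathbf1_B$ and $F=u(1-\mathbf1_A)$.
\end{proof}

Next we bound $\alpha_\mu$ from below. Let $\bar N$ be the tail function of the
standard Gaussian law. The first bound is the theorem of \cite{grs15}, and we
recall its proof.

\begin{lemma}\label{lem-lower}
For all $t>0$ and all integers $k\geq1$,
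$$
\alpha_\mu(t)\geq\bar N(t/\sigma),\qquad
\alpha_\mu(t)\geq\tfrac18e^{-\Psi(t)},\qquad
\alpha_\mu\big(t\sqrt{k/2}\big)\geq\alpha_\mu(t)^k.
$$
\end{lemma}

\begin{proof}
Let $f$ be bounded and Lipschitz, with mean $0$ and variance $1$, and let
$\theta>0$ satisfy $\theta^2>\int|\nabla^-f|^2d\mu$. Take $p=2$ and
$\e=t/(\theta\sqrt n)$ in Lemma~\ref{lem-lin}. Let $m_n$ be a median of
$\sum_if(x_i)$. The sets
$$
A=\Big\{\sum_if(x_i)\leq m_n\Big\},\qquad
B=\Big\{\sum_iQ_\e f(x_i)\geq m_n+\frac{t^2}{2\e}\Big\}
$$
satisfy $d_2(A,B)\geq t$. For large $n$, the sum $\sum_i(f-Q_\e f)(x_i)$ has
bounded variance, and its mean is at most $n\e\theta^2/2$. Both $n\e\theta^2/2$
and $t^2/(2\e)$ equal $t\theta\sqrt n/2$. By the central limit theorem,
$m_n=o(\sqrt n)$ and $\liminf_n\mu^{\otimes n}(B)\geq\bar N(t\theta)$. Optimizing
in $f$ and $\theta$ gives the first bound.

Let $A,B$ be as in the definition of $\Psi(t)$. Put $\eta=1-\mu(A)\in(0,1/2]$ and
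$n=\lfloor1/(2\eta)\rfloor$, so that $1/4\leq n\eta\leq1/2$. Then
$\mu^{\otimes n}(A^n)\geq1/2$. The set of points with one coordinate in $B$ and
the others in $A$ is at distance at least $t$ from $A^n$. Its measure is
$n\mu(B)\mu(A)^{n-1}\geq\mu(B)/(8\eta)$. This is the second bound.

Finally let $A,B\subset E^n$ be as in the definition of $\alpha_\mu(t)$. In
$(E^n)^k$, the set of points having at least $k/2$ blocks in $A$ has measure at
least $1/2$. Its distance to $B^k$ is at least $t\sqrt{k/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Put $\Theta(0)=0$. The ratio $\Theta(t)/t^2$ is nonincreasing and at most
$1/\sigma^2$. Since $c_\mu$ is nondecreasing,
$\Theta(t)=\inf_{s>0}\max(1,t^2/s^2)\,c_\mu(s)$, so $\Theta$ is nondecreasing.
It follows that $\Theta$ is a cost, that $\Theta(2t)\leq4\Theta(t)\leq4c_\mu(t)$,
and that
\begin{equation}\label{eq-sub}
\sum_i\Theta(d(x_i,y_i))\geq\Theta(d_2(x,y)).
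\end{equation}
By Theorem~\ref{th-transport}, $\Delta(\mu,\la\Theta/4)=0$.
Proposition~\ref{prop-tens} and \eqref{eq-sub} give the upper bound, with
$a=\la/4$.

For the lower bound, let $0<s\leq t$. If $s\leq\sigma$, the first bound of
Lemma~\ref{lem-lower} and $\bar N(x)\geq e^{-x^2}/3$ give
$$
\alpha_\mu(t)\geq\frac13\exp\Big(-\frac{t^2}{s^2}c_\mu(s)\Big).
$$
If $s>\sigma$, take $k=\lceil2t^2/s^2\rceil\leq3t^2/s^2$. The other two bounds
give
$$
\alpha_\mu(t)\geq\alpha_\mu(s)^k\geq e^{-k(\log8+\Psi(s))}
\geq\exp\Big(-7\frac{t^2}{s^2}c_\mu(s)\Big).
$$
We conclude by taking the supremum over $s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
Assume (i). Since $\Phi$ is unbounded, $\alpha_\mu(t)<1/2$ for some $t$, and
Lemma~\ref{lem-lower} gives $\sigma<\infty$. The same lemma gives
$a\Phi\leq\Psi+\log(8b)$. Hence (ii) holds.

Assume (ii). Then $\Phi/K\leq c_\mu$, and $\Phi(2t)\leq4\Phi(t)$ by $(\bf H)$. So
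Theorem~\ref{th-transport} applies to the cost $\la\Phi/(4K)$. With
Proposition~\ref{prop-tens}, we get (iii) and (iv) with constant $4K/\la$.

If (iii) holds, the second part of Theorem~\ref{th-transport}, applied to
$\Phi/\kappa$, gives $K\leq\kappa/2+2\kappa$. Finally (iv) implies (i), because
$\Phi$ satisfies \eqref{eq-sub}.
\end{proof}

\subsection{Finite products}

When $C_P=\infty$, concentration depends on the number of factors. It can still
be read from the factors, by truncating the cost. Let $(E_i,d_i,\mu_i)$ and $P$ be
as in Proposition~\ref{prop-tens}. Let $1\leq p<\infty$ and
$d_p(x,y)^p=\sum_id_i(x_i,y_i)^p$. For $t>0$ and $u\geq1$, put
$$
\delta_i(t,u):=\frac1u\sup\left\{\log\int e^{ug}d\mu_i+\log\int e^{-uf}d\mu_i\right\},
$$
where the supremum runs over $f,g:E_i\to[0,1]$ such that
$g(x)-f(y)\leq(d_i(x,y)/t)^p$. We call \emph{half-space} a set of the form
$\{x;\ \sum_if_i(x_i)\leq m\}$.

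\begin{theorem}\label{th-finite}
Let $t>0$ and $u\geq1$.
\begin{enumerate}
\item If $\sum_i\delta_i(t,u)\leq1/2$, then $P(A)P(B)\leq e^{-u/2}$ for all sets
with $d_p(A,B)\geq t$.
\item If $\sum_i\delta_i(t,u)>1/2$, there exist two half-spaces with
$d_p(A,B)\geq t/4$ and $P(A)P(B)\geq e^{-200u}$.
\end{enumerate}
\end{theorem}

The second part is a non-asymptotic form of the large deviation arguments of
\cite{abs,goz09,yu}, which let $n\to\infty$ with equal factors.

\medskip

\begin{proof}
1. Let $c(s)=u\min((s/t)^p,1)$, and let $(f,g)$ be $c$-admissible on $E_i$. After
adding a common constant, $\inf f=0$, and then $g\leq u$. Replacing $f$ by
$\min(f,u)$ and $g$ by $g_+$ preserves admissibility and does not decrease the
two integrals. Hence $\Delta(\mu_i,c)\leq u\,\delta_i(t,u)$. If $d_p(x,y)\geq t$
then $\sum_ic(d_i(x_i,y_i))\geq u$, and we apply Proposition~\ref{prop-tens}.

2. Choose pairs $(f_i,g_i)$ as in the definition of $\delta_i$ such that the
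numbers
$$
b_i=\frac1u\Big(\log\int e^{ug_i}d\mu_i+\log\int e^{-uf_i}d\mu_i\Big)
$$
are nonnegative and $\sum_ib_i>1/2$. Let $\nu_i$ and $\nu_i'$ be the probability
measures proportional to $e^{ug_i}\mu_i$ and $e^{-uf_i}\mu_i$. Then
$$
a_i:=\int g_i\,d\nu_i-\int f_i\,d\nu_i'
=b_i+\frac{H(\nu_i|\mu_i)+H(\nu_i'|\mu_i)}u\in[0,1].
$$
So there is a set $I$ of indices with $1/2<\sum_{i\in I}a_i\leq3/2$. Let $\nu$
and $\nu'$ be the product measures with factors $\nu_i$ and $\nu_i'$ for
$i\in I$, and $\mu_i$ for $i\notin I$. We have $H(\nu|P)+H(\nu'|P)\leq3u/2$. With
$F=\sum_{i\in I}f_i(x_i)$ and $G=\sum_{i\in I}g_i(x_i)$, define
$$
A=\Big\{F\leq\int F\,d\nu'+\frac18\Big\},\qquad
B=\Big\{G\geq\int G\,d\nu-\frac18\Big\}.
$$
For $x\in B$ and $y\in A$ we have $(d_p(x,y)/t)^p\geq G(x)-F(y)\geq1/4$. Thus
$d_p(A,B)\geq t/4$.

Under $\nu$, the variable $Z=G-\int G\,d\nu$ is a sum of independent centered
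variables bounded by $1$. Let $v$ be its variance. If $v\leq1$, Cantelli's
inequality gives $\nu(Z\geq-1/8)\geq1/65$. If $v>1$, then
$\mathbb EZ^4\leq3v^2+v\leq4v^2$. By H\"older's inequality
$(\mathbb E|Z|)^2\geq v^3/\mathbb EZ^4\geq v/4$, and so
$\nu(Z>0)\geq(\mathbb EZ_+)^2/v\geq1/16$. In both cases $\nu(B)\geq1/65$, and in
the same way $\nu'(A)\geq1/65$.

Inequality \eqref{eq-ent}, applied to $\mathbf1_B\log(1/P(B))$, gives
$\nu(B)\log(1/P(B))\leq H(\nu|P)+\log2$, and similarly for $A$. Therefore
$$
-\log\big(P(A)P(B)\big)\leq65\Big(\frac{3u}2+2\log2\Big)\leq200u.
$$
\end{proof}

\subsection{The inequalities $T_p$ for $1<p<2$}

The inequality $T_p$ reads $W_p(\nu,\mu)^2\leq\kappa_pH(\nu|\mu)$ for all $\nu$,
and $\kappa_p$ denotes the best constant. Let $S$ be the smallest constant such
that $\mu(B)\leq2e^{-t^2/S}$ whenever $\mu(A)\geq1/2$ and $d(A,B)\geq t$. It is
finite if and only if $e^{\e d(x_0,\cdot)^2}$ is integrable for some $\e>0$, a
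condition which characterizes $T_1$ \cite{dgw}. Corollary~\ref{cor-main} covers
$T_2$. The remaining cases are as follows.

\begin{theorem}\label{th-p}
Let $1<p<2$ and $1/p+1/q=1$. There is a constant $M_p$, depending only on $p$,
such that
$$
\max(V_q,S/2)\leq\kappa_p\leq M_p\max(V_q,S).
$$
\end{theorem}

\begin{proof}
For the lower bound assume that $\kappa_p<\infty$. Following Marton
\cite{marton}, we apply $T_p$ to $\mu$ conditioned on $A$ and on $B$. The
triangle inequality gives $t^2\leq2\kappa_p\log(2/\mu(B))$, so
$S\leq2\kappa_p$. Next let $f$ be bounded and Lipschitz, with mean $0$ and
variance $1$. For small $\eta>0$, the measure $\nu=(1+\eta f)\mu$ satisfies
$H(\nu|\mu)\leq\eta^2$, and so
$$
\int Q_\e f\,d\nu-\int f\,d\mu\leq\frac{\kappa_p^{p/2}\eta^p}{p\,\e^{p-1}}.
$$
Take $\e=\theta\eta$, divide by $\eta$ and let $\eta\to0$. By
Lemma~\ref{lem-lin},
$$
1\leq\frac\theta q\int|\nabla^-f|^qd\mu+\frac{\kappa_p^{p/2}}{p\,\theta^{p-1}}.
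$$
Optimizing in $\theta>0$ gives $V_q\leq\kappa_p$.

For the upper bound we scale the distance so that $V_q\leq1$ and $S\leq1$. Below,
$M$ denotes constants depending only on $p$, and $\gamma=2/(2-p)$. Let $s>0$,
$c(t)=st^p$, and let $\la$ be as in Theorem~\ref{th-transport}. We claim that
every $c$-triple satisfies
\begin{equation}\label{eq-claim}
\log\int e^{\la g}d\mu+\log\int e^{-\la f}d\mu\leq Ms^\gamma.
\end{equation}
Let $D$ and $D'$ be the distances to the sets $\{h\leq0\}$ and $\{h\geq0\}$. Then
$g\leq sD^p$ and $-f\leq sD'^p$, and both $D$ and $D'$ have tails at most
$2e^{-t^2}$.

If $s\geq1$, \eqref{eq-claim} follows from $sD^p\leq D^2/2+Ms^\gamma$ and
$\int e^{D^2/2}d\mu\leq3$, together with the same bounds for $D'$. If $s<1$ and
$w\geq1$, then
$$
\mu(z>w)\leq4e^{-(w/s)^{2/p}}\leq4e^{-1/(2s)}e^{-w/2}\leq Ms^\gamma e^{-w/2}.
$$
Young's inequality gives $s^{2/p}R^{2/q}\leq R+s^\gamma$ for $R\geq0$. So
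Lemma~\ref{lem-tail} and Proposition~\ref{prop-small} yield
$$
\int z^2e^{z/4}d\mu\leq544\int\rho\,d\mu+Ms^\gamma.
$$
Since $C_1\geq2$, the claim follows from \eqref{eq-key}.

By Lemma~\ref{lem-triple} and \eqref{eq-dual}, we deduce that
$\la2^{-p}s\,W_p^p(\nu,\mu)\leq H(\nu|\mu)+Ms^\gamma$ for all $s>0$. When
$0<H(\nu|\mu)<\infty$, the choice $s=H(\nu|\mu)^{1/\gamma}$ gives
$W_p^p(\nu,\mu)\leq M\,H(\nu|\mu)^{p/2}$. The other cases are trivial.
\end{proof}

\end{document}
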